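# The Density Problem in $\ell_p^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider densities of Radon measures on $\mathbb R^d$ taken over the balls of the $\ell_p$ norm, $1<p<\infty$. We prove that a measure is $n$-rectifiable if its $n$-dimensional density exists and is positive and finite almost everywhere. It is even enough that the upper and lower densities be close. This extends Preiss's theorem from $p=2$ to all such $p$, in every dimension and codimension. We also prove that the uniform measures of $\ell_p^d$ are uniformly rectifiable.

## 1. Introduction

Fix $1<p<\infty$ and, for $x\in\mathbb R^d$, write
$$N(x):=\sum_{i=1}^d|x_i|^p,\qquad B(x,t):=\{y:N(y-x)\le t^p\}.$$
A Radon measure $\mu$ is *$n$-rectifiable* if $\mu\ll\mathcal H^n$ and $\mu$ is carried by countably many $n$-dimensional Lipschitz graphs. For $s>0$, let $\Theta_*^s(\mu,x)$ and $\Theta^{s,*}(\mu,x)$ be the lower and upper limits of $t^{-s}\mu(B(x,t))$ as $t\to0$.

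Suppose that these limits agree and are positive and finite $\mu$-almost everywhere. For $p=2$, Marstrand [Mar64] proved that $s$ is an integer, and Preiss [Pre87] proved that $\mu$ is rectifiable. Preiss's argument expands moments of the measure by means of the scalar product. Whether his theorem survives for other norms is a long-standing question; see [DL08] and the introductions of [Mer22, DM25]. Here we answer it for the $\ell_p$ norms.

**Theorem 1 (Density theorem).** *For $1<p<\infty$, $d\ge1$ and $s>0$ there is $\delta>0$ with the following property. If a non-zero Radon measure $\mu$ on $\mathbb R^d$ satisfies*
$$0<\Theta^{s,*}(\mu,x)\le(1+\delta)\,\Theta^s_*(\mu,x)<\infty\qquad\text{for }\mu\text{-a.e. }x,$$
*then $s$ is an integer and $\mu$ is $s$-rectifiable.*

A rectifiable measure has a tangent plane almost everywhere, and hence a density for any norm. This gives a characterization.

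**Corollary 1.1.** *A Radon measure $\mu$ is $n$-rectifiable if and only if $\lim_{t\to0}t^{-n}\mu(B(x,t))$ exists and is positive and finite for $\mu$-almost every $x$.*

To our knowledge, this was not known for any $p\ne2$ and any $2\le n\le d-1$. The closest results are the following.

- Wilson [Wil23] extended the Marstrand–Mattila theorem to strictly convex norms. It concerns Hausdorff measure on a set of density exactly one.
- Lorent [Lor03] proved that locally $2$-uniform measures in $\ell_\infty^3$ are rectifiable.
- Del Nin and Merlo [DM25] proved that $s$ is an integer for every norm in the plane. For even $p$, integrality can also be obtained by the analytic method of [KP02, CT15].

Rectifiability in codimension one has been obtained for the Korányi metrics of the Heisenberg groups [Mer22] and of parabolic space [MMP22]. Pigati [Pig26] recently gave a new proof of the Euclidean theorem.

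Our second result concerns the measures that arise as blow-ups.

**Definition 1.2 (Uniform measure).** A non-zero Radon measure $\nu$ is *$s$-uniform* if $\nu(B(x,t))=t^s$ for all $x\in\operatorname{supp}\nu$ and $t>0$. For a linear subspace $V$, we write $\mathcal L_V$ for Lebesgue measure on $V$, normalized to be uniform.

Uniform measures need not be flat, even when $p=2$ [Pre87]. Tolsa [Tol15] proved that the Euclidean ones are uniformly rectifiable.

**Theorem 2 (Uniform measures).** *There is $c=c(p,d)>0$ such that, for every $n$-uniform measure $\nu$, every $x\in\operatorname{supp}\nu$ and every $t>0$, some $n$-dimensional Lipschitz graph $\Gamma$ of constant at most $1/c$ satisfies $\nu(\Gamma\cap B(x,t))\ge ct^n$.*

We do not settle the endpoints $p=1$ and $p=\infty$.

### Outline of the proof.

We adapt the strategy that Jaye and Wang [JW26] use for the usual square function, which builds on work of David–Semmes, Léger and Tolsa [DS91, Lég99, Tol08]. A blow-up argument supplies flatness. A stopping time then produces a graph, and the stopped set is bounded by the energy of that graph. The energy is estimated by Taylor expanding a kernel and bounding the leading term from below with the Fourier transform.

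Our hypothesis provides no square function, so the upper bound for the energy needs another source. We use conservation of mass. Where a nearly uniform measure leaves a plane, its projection has excess mass, and in a flat ball there is almost no excess available.

The $\ell_p$ sphere causes two further difficulties. It is not $C^2$ when $p<2$, and its curvature vanishes on the coordinate hyperplanes when $p>2$. Leaving the plane by a height $\rho$ may change the density by as little as $\rho^{\max(2,p)}$. We show that the singularities of the norm contribute only $\rho^{p+1}$ at scale $\rho$, which is smaller. The degenerate directions produce a non-quadratic energy, which we control by convexity.

### Outline of the paper.

Section 2 states the main lemma and deduces both theorems. Section 3 sets up the stopping time, and Section 4 contains the Fourier calculation. Section 5 compares a nearly flat uniform measure with a smooth graph. Section 6 sums these comparisons and finishes the main lemma. Section 7 constructs flat blow-ups, and Appendix A proves the kernel estimates.

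## 2. Main Lemma

Write $\mu_{x,t}(E):=t^{-s}\mu(x+tE)$, and fix a metric $d_*$ for the weak convergence of Radon measures.

**Definition 2.1.** A pair $(\mu,F)$, with $F$ compact and $F\cap B(0,1)\neq\emptyset$, is *$\eta$-almost uniform* if

1. $|t^{-s}\mu(B(x,t))-1|\le\eta$ for $x\in F$ and $0<t\le1/\eta$;
2. $\mu(B(0,1/\eta)\setminus F)\le\eta$.

**Lemma 2.2 (Main Lemma).** *Let $V$ be a subspace of dimension $s=n$. There are $\eta,c_0>0$ such that, if $(\mu,F)$ is $\eta$-almost uniform and $d_*(\mu,\mathcal L_V)<\eta$, then some $n$-dimensional Lipschitz graph $\Gamma$ of constant at most $1/c_0$ satisfies*
$$\mu\big(F\cap\Gamma\cap B(0,1/c_0)\big)\ge c_0 .$$

Two facts about limits bring us into this situation.

**Lemma 2.3.** *Let $(\mu_j,F_j)$ be $\eta_j$-almost uniform, with $\eta_j\to0$. A subsequence of $\mu_j$ converges to an $s$-uniform measure $\nu$. Along it, $\operatorname{supp}\nu$ is the set of limits of points of $F_j$.*

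*Proof.* By (1), the $\mu_j$ are locally uniformly bounded, so a subsequence has a limit $\nu$. If $y$ is a limit of points of $F_j$, then (1) gives $\nu(B(y,t))=t^s$ for all but countably many $t$, and hence for all $t$. By (2), every point of $\operatorname{supp}\nu$ is such a limit. ∎

In particular, the $s$-uniform measures whose supports meet a given compact set form a compact family. The second fact is proved in Section 7.

**Proposition 2.4.** *Let $\nu$ be $s$-uniform, with $0\in\operatorname{supp}\nu$. Then $s$ is an integer. Moreover, $\nu_{y_k,t_k}\to\mathcal L_V$ for some $s$-dimensional subspace $V$, some $y_k\in\operatorname{supp}\nu$ tending to $0$, and some $t_k\to0$.*

*Proof of Theorem 1 using Lemma 2.2.* Finite upper density implies $\mu\ll\mathcal H^s$. Suppose that the theorem fails for $\delta=1/j$, for every $j$, and let $\mu$ be the $j$-th counterexample. If $s$ is an integer, there is a Borel set $E$ of positive measure that meets every Lipschitz graph in a $\mu$-null set. Otherwise take $E=\mathbb R^d$.

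The sets
$$\{x\in E:\ \theta\le t^{-s}\mu(B(x,t))\le(1+3/j)\theta\ \text{ for }0<t<t_0\},\qquad \theta,t_0\in\mathbb Q_+,$$
cover almost all of $E$. Choose a compact subset of positive measure in one of them. Dilate about one of its $\mu$-density points and divide by $\theta$. This gives a $(3/j)$-almost uniform pair $(\mu_j,F_j)$.

By Lemma 2.3 we may assume $\mu_j\to\nu$, with $\nu$ uniform and $0\in\operatorname{supp}\nu$. Proposition 2.4 shows that $s$ is an integer and provides $V$. Take $\eta$ from Lemma 2.2, and fix $y\in\operatorname{supp}\nu$ and $t$ with $d_*(\nu_{y,t},\mathcal L_V)<\eta$. For large $j$, Lemma 2.2 applies to $((\mu_j)_{y,t},(F_j-y)/t)$. This contradicts the choice of $E$. ∎

*Proof of Theorem 2.* Otherwise there are $n$-uniform measures $\nu_j$, with $0\in\operatorname{supp}\nu_j$, such that $\nu_j(\Gamma\cap B(0,1))<1/j$ for every graph of constant at most $j$. Pass to a limit and choose $V,y,t$ as above, with $B(y,t/c_0)\subset B(0,1)$. For all large $j$, Lemma 2.2 gives a graph of constant at most $1/c_0$ and mass at least $c_0t^n$ in this ball. This is a contradiction. ∎

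### Outline of proof of Main Lemma

We discard a set $F_1$ near which $F$ is sparse, and stop at a point when the average distance to a translate of $V$ exceeds a small threshold $\alpha$. The points that never stop lie on a Lipschitz graph. Near each stopping scale, $\mu$ is close to a nearly flat uniform measure, which Proposition 5.1 replaces by a smooth graph. After gluing, the total energy of these graphs is $O(\alpha^{2+2\varepsilon})$. Each stopped ball uses energy comparable to at least $\alpha^2$ times its mass. So the stopped set $F_2$ has measure $O(\alpha^{2\varepsilon})$.

## 3. Construction of the Lipschitz Graph

We fix $V$ until the end of Section 6. The case $n=d$ is trivial, so assume $n<d$. Constants may depend on $p$, $d$ and $V$. Set
$$q:=\max(2,p),\qquad \gamma:=\frac{p+1-q}{2}=\frac{\min(1,p-1)}2,\qquad \kappa:=\frac{2}{n+q}.$$

### 3.1. Coordinates

Let $\phi(t)=c_V\exp(-1/(1-t))$ for $t<1$ and $\phi(t)=0$ otherwise. Put $f:=\phi\circ N$, with $c_V$ chosen so that $\int f\,d\mathcal L_V=1$.

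Call a coordinate *active* if it does not vanish identically on $V$. Let $X$ be the span of the active coordinate axes, and $Z$ the span of the others. By integration by parts, the map
$$x\mapsto-\int(\nabla f(v)\cdot x)\,v\,d\mathcal L_V(v)$$
is a projection of $X$ onto $V$. Let $W$ be its kernel. Then $\mathbb R^d=V\oplus W\oplus Z$, and we write
$$x=v+w+z,\qquad \pi x=v,\qquad x^\perp=w+z,$$
with primes for a second point $x'$. Note that $N(x)=N(v+w)+N(z)$.

Choose a Euclidean norm $|\cdot|$ for which the three summands are orthogonal and $\mathcal L_V=dv$. Its open balls are $U(x,t)$. Put $U_R=U(0,R)$ and $V_R=V\cap U_R$. Heights are measured by
$$e(x):=|w|^2+N(z).$$
We have $e(x+x')\lesssim e(x)+e(x')$. For $0<\rho\le1$,
$$e(x/\rho)\le\rho^{-q}e(x),\qquad\text{and}\qquad e(x)\gtrsim\rho^{q-1}|x^\perp|\ \text{ if }|x^\perp|\ge\rho. \tag{3.1}$$

**Definition 3.1.** An $n$-uniform measure $\nu$ is *$(\alpha,R)$-flat* if its support meets $U_{100n}$ and $\int_{U_R}e\,d\nu\le\alpha^2$.

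### 3.2. The stopping time

Let $(\mu,F)$ be as in Lemma 2.2. We first fix $R$ as in Proposition 5.1, then a small $\alpha$, and finally $\eta$. The symbol $o(1)$ refers to $\eta\to0$ with $\alpha$ fixed.

Let $F_1$ be the set of $x\in F\cap U_{10}$ such that $\mu(U(x,t)\setminus F)>\eta^{1/2}t^n$ for some $t\le1$. Put $F':=(F\cap U_{10})\setminus F_1$. The Vitali covering lemma gives $\mu(F_1)\lesssim\eta^{1/2}$, so
$$\mu(U_{10}\setminus F')=o(1). \tag{3.2}$$
For $x\in F'$ and $t\le1$, the pair $(\mu_{x,t},(F-x)/t)$ is $o(1)$-almost uniform. By Lemma 2.3, $\mu_{x,t}$ is within $o(1)$ of a uniform measure whose support contains $0$, uniformly in $x$ and $t$.

For $x\in F'$ define
$$\beta(x,t)^2:=\min_{c\in W\oplus Z}\ t^{-n}\int_{U(x,t)}e\Big(\frac{x'-c}{t}\Big)d\mu(x'),\qquad h(x):=\sup\{t\le1:\beta(x,t)>\alpha\},$$
where $\sup\emptyset=0$. Set
$$F_0:=\{x\in F':h(x)=0\},\qquad F_2:=(F'\cap U_1)\setminus F_0.$$
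Since $\mu$ is close to $\mathcal L_V$, we have $|x^\perp|+h(x)=o(1)$ uniformly on $F'$. By (3.2), $\pi F'$ is $o(1)$-dense in $V_9$.

**Lemma 3.2.** *For $x,x'\in F'$,*
$$|x^\perp-x'^\perp|\lesssim\alpha^\kappa\big(|\pi x-\pi x'|+h(x)\big).$$
*In particular, $F_0$ lies on a Lipschitz graph $\Gamma$ over $V$ of constant $O(\alpha^\kappa)$.*

*Proof.* Let $h(x)<t\le1$, let $c$ attain $\beta(x,t)$, and let $x'\in F'$ satisfy $|x'-x|\le t/2$. Suppose that $|x'^\perp-c|\ge2\rho t$ with $\rho\le1/2$. Integrating over $U(x',\rho t)$ and using (3.1) gives $\rho^{n+q}\lesssim\alpha^2$. Hence
$$|x'^\perp-c|\lesssim\alpha^\kappa t. \tag{3.3}$$
If $|x-x'|\le1/4$, apply this to both points with $t=2\max(|x-x'|,h(x))$, and absorb the term $\alpha^\kappa|x^\perp-x'^\perp|$. For more distant points, use $|x^\perp|+|x'^\perp|=o(1)$. ∎

### 3.3. Whitney cubes

Take $0<h_0<\eta$. No estimate below depends on $h_0$. The function
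$$D(y):=h_0+\inf_{x\in F'}\big(|y-\pi x|+h(x)\big),\qquad y\in V,$$
is $1$-Lipschitz and is $o(1)$ on $V_9$. Consider the maximal dyadic cubes $I\subset V$ with $20\operatorname{diam}I\le\inf_ID$. On $3I$ we have $19\le D/\operatorname{diam}I\le43$. Thus the cubes $3I$ have bounded overlap, and the side lengths differ by a factor of at most $2$ when $3I\cap3J\ne\emptyset$.

Let $(\varphi_I)$ be a smooth partition of unity with $\operatorname{supp}\varphi_I\subset2I$ and $|\nabla^j\varphi_I|\lesssim_j\ell(I)^{-j}$. We only use cubes for which $3I$ meets $V_4$. The centre of $I$ is $y_I$.

**Lemma 3.3.** *For each such $I$ there is $c_I\in W\oplus Z$ such that $\mu_{y_I+c_I,\ell(I)}$ is within $o(1)$ of a $(C\alpha,R)$-flat measure, and*
$$|x^\perp-c_I|\lesssim\alpha^\kappa\big(|\pi x-y_I|+\ell(I)\big)\qquad\text{for }x\in F'. \tag{3.4}$$
*Moreover $c_I=o(1)$, and $|c_I-c_J|\lesssim\alpha^\kappa\ell(I)$ when $3I\cap3J\neq\emptyset$.*

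*Proof.* Choose $x_I\in F'$ with $|y_I-\pi x_I|+h(x_I)\le43\operatorname{diam}I$. Let $c_I$ attain $\beta(x_I,t)\le\alpha$ for $t=(R+100n)\ell(I)$. By (3.3), $|x_I^\perp-c_I|\lesssim\alpha^\kappa\ell(I)$. The bounds on $c_I$ now follow from Lemma 3.2.

The rescaled measure is a bounded translate of $\mu_{x_I,\ell(I)}$, and its integral of $e$ over $U_R$ is $O(\alpha^2)$. So every limit of such measures as $\eta\to0$ is $(C\alpha,R)$-flat. ∎

## 4. The Density Kernel Near a Plane

### 4.1. Preliminaries

For any kernel $k$, write $k_r=r^{-n}k(\cdot/r)$. All convolutions are taken along $V$. Since $f$ is a function of the norm, every $n$-uniform measure satisfies
$$\int f_r(x-x')\,d\nu(x')=1\qquad(x\in\operatorname{supp}\nu,\ r>0). \tag{4.1}$$

On $V$ we define
$$f_0:=f,\qquad f_1:=\nabla_wf,\qquad f_2:=\nabla_w^2f,\qquad g:=-\phi'\circ N\ge0,$$
and we put $f_{j,r}:=(f_j)_r$. For a symmetric bilinear form $k$, we abbreviate $k[w]=k[w,w]$. The functions $f_0,f_2,g$ are even. The function $f_1$ is odd, and its first moments vanish by the choice of $W$. When $p<2$, $f_2$ may be unbounded, but it is integrable.

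Fix $\psi\in C_c^\infty(V)$ with integral $1$ and vanishing moments of orders $1,\dots,\lceil p\rceil+2$. For $0<r\le2$ we decompose $f_r$ on $X$ as
$$f_r=\sum_{\rho=1,\frac12,\frac14,\dots}k^\rho,\qquad k^1:=f_r*\psi,\qquad k^\rho:=f_r*(\psi_\rho-\psi_{2\rho})\quad(\rho<1).$$
The series converges uniformly, and all its terms are supported in a fixed ball. The following lemma is proved in Appendix A.

**Lemma 4.1.** *We have $\|f_2(\cdot+v)-f_2\|_{L^1(V)}\lesssim|v|^\gamma$ and*
$$\big\|f(\cdot+w)-f_0-f_1\cdot w-\tfrac12f_2[w]\big\|_{L^1(V)}\lesssim|w|^{2+\gamma}. \tag{4.2}$$
*For $j\ge0$ and $l\le2$,*
$$|\nabla_v^j\nabla_w^lk^\rho|\lesssim_j r^{-C}\rho^{p-j-l}\,\Xi_\rho,\qquad\text{where}\quad \Xi_\rho(x):=\rho+\sum_{i\text{ active}}\Big(1+\frac{|x_i|}{\rho}\Big)^{-2}. \tag{4.3}$$

### 4.2. Fourier calculation

For a linear map $M:V\to W$ and for $\xi\in V$, set
$$\mathcal Q(M):=-\frac12\int_Vf_2(v)[Mv]\,dv,\qquad \Sigma(\xi):=-\frac12\int_V(1-\cos\xi\cdot v)^2f_2(v)\,dv.$$
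Unlike in the Euclidean case, $f_2$ need not have a sign. Positivity comes instead from two classical results.

- Marginals of log-concave functions are log-concave [Pré73].
- If $\Psi$ is even and log-concave on $\mathbb R^2$, with $0<\int\Psi<\infty$, then $x\mapsto(\int_0^\infty\Psi(tx)\,dt)^{-1}$ is a norm. This is Ball's form of Busemann's theorem [Bal88].

**Lemma 4.2.**

1. *The form $-\int_Vf_2$ is positive definite on $W$.*
2. *$\int\mathcal Q(\nabla A)\gtrsim\int|\nabla A|^2$ for every smooth compactly supported $A:V\to W$.*
3. *There are $T,C,c>0$ such that $\Sigma(\xi)[\zeta]\ge c|\zeta|^2$ for $|\xi|\ge T$ and $\zeta\in W$, while for $0<|\xi|\le T$,*
$$\Sigma(\xi)[\zeta]+C|\xi|^4\int_T^{2T}\big|\hat f_1(t\xi/|\xi|)\cdot\zeta\big|^2dt\ge c|\xi|^4|\zeta|^2 .$$

*Proof.* Choose $v_0\in V$ with $N(v_0)<1$ and with no active coordinate equal to zero. The convex function $-\log f$ has positive definite Hessian on $X$ near $\pm v_0$. Let $b\ge0$ be a sufficiently small even bump function there, with $b(v_0)>0$. Then $\tilde f:=f\exp(b|w|^2)$ is even and log-concave on $X$. Its coefficients on $V$ are
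$$\tilde f_0=f_0,\qquad \tilde f_1=f_1,\qquad \tilde f_2=f_2+2bf_0\,\mathrm{Id}.$$
Thus weak inequalities for $\tilde f_2$ will give strict ones for $f_2$.

Fix unit vectors $a\in V$ and $\zeta\in W$. The function
$$\Psi(t,\lambda):=\int_{V\cap a^\perp}\tilde f(ta+v+\lambda\zeta)\,dv$$
is even and log-concave. The only singularities of $\nabla^2\tilde f$ are of size $|x_i|^{p-2}$. They are uniformly integrable on the planes and on the slices $t\ne0$ used below. We may therefore differentiate twice under the integrals at $\lambda=0$.

The function $\lambda\mapsto\int\Psi(t,\lambda)\,dt$ is even and log-concave, so it is maximal at $0$. Hence $\int\tilde f_2[\zeta]\le0$, which gives (1).

By Ball's theorem, the reciprocal of $\lambda\mapsto\int\Psi(t,\lambda t)\,dt$ is convex. Its derivative at $0$ vanishes, because the first moments of $f_1$ do. Hence $\int(a\cdot v)^2\tilde f_2[\zeta]\le0$, and so $\mathcal Q(\zeta\otimes a)>0$. Plancherel's theorem gives (2).

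As $\xi\to\infty$, $\Sigma(\xi)\to-\frac34\int f_2$, and (1) provides $T$. Suppose now that $\hat f_1(ta)\cdot\zeta=0$ for $t\in[T,2T]$. By analyticity this holds for all $t$, so $\partial_\lambda\Psi(t,0)\equiv0$. Log-concavity then gives $\partial_\lambda^2\Psi(t,0)\le0$ for $t\ne0$ wherever $\Psi(t,0)>0$. On the remaining slices $\tilde f_2$ vanishes. Therefore
$$\int m(a\cdot v)f_2(v)[\zeta]\,dv<0$$
for every continuous $m$ that is positive almost everywhere.

Apply this to $m(t)=r^{-4}(1-\cos rt)^2$ for $0<r\le T$, and to its limit $t^4/4$. The function $r^{-4}\Sigma(ra)[\zeta]$ extends continuously to the compact set of triples $(r,a,\zeta)$ with $0\le r\le T$. It is positive wherever the integral in (3) vanishes. Compactness gives $C$ and $c$. ∎

Since $\Sigma$ is real and $\hat f_1$ is purely imaginary, (3) also holds for complex $\zeta$, with the Hermitian extension of $\Sigma$.

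## 5. Comparison Estimates

This section proves the following estimate for a single uniform measure. Its essential feature is that the errors are of higher order than $\alpha^2$.

**Proposition 5.1.** *There are $\varepsilon,c>0$ and $K,R<\infty$ such that, for each small $\alpha$, there is $\rho\in[\alpha^{\kappa/2},1/10]$ with the following property. For every $(\alpha,R)$-flat $\nu$ there is a smooth map $A=A^w+A^z:V_{2n}\to W\oplus Z$, with $|A|\le1$, such that:*

1. *$\|A^w\|_{H^2(V_{2n})}\lesssim\alpha^{1-\varepsilon}$.*
2. *$\nu(U(y,\rho/10))\approx\nu(U(y,\rho))\approx\rho^n$ for $y\in V_{2n}$, and*
$$\rho^{-n}\int_{V_{2n}}\int_{U(y,\rho)}e(x-A(y))\,d\nu(x)\,dy\lesssim\alpha^{2+16\varepsilon}.$$
3. *For non-negative $\chi\in C_c^\infty(V_{2n})$,*
$$\int_{|x^\perp|\le1}\chi(v)\,d\nu\ge\int_V\chi\,\big(1+\mathcal Q(\nabla A^w)+c|\nabla A^z|^p\big)-C\alpha^{2+16\varepsilon}\|\chi\|_{C^K}.$$

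Throughout the section, $\nu$ is $(\alpha,R)$-flat, and we use three conventions.

- All estimates are *local*. For every $L$, they hold with points, domains of integration and supports of test functions restricted to $U_L$, provided $R$ is large and $\alpha$ is small. Multiplicative constants may depend on $L$, but exponents do not.
- An estimate for a test function $\chi\in C_c^\infty(V)$ carries an unwritten factor $\|\chi\|_{C^K}$, for some finite $K$.
- $P\lessapprox P'$ means that $P\lesssim\alpha^{-\epsilon'}P'$ for every $\epsilon'>0$. Here $R$, $K$ and the constant may depend on $\epsilon'$.

### 5.1. Localization

**Lemma 5.2.** *For $0<\rho\le1$,*
$$\int_{|x^\perp|>\rho}|x^\perp|\,d\nu\lesssim\rho^{1-q}\alpha^2,\qquad \mathcal L_V\{y:\operatorname{dist}(y,\operatorname{supp}\nu)\ge\rho\}\lesssim\rho^{-q}\alpha^2 .$$
*Moreover, $|x^\perp|\lesssim\alpha^\kappa$ on $\operatorname{supp}\nu$, and $\operatorname{dist}(y,\operatorname{supp}\nu)\lesssim\alpha^\kappa$ on $V$.*

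*Proof.* The first bound follows from (3.1). For the second, we claim that there is $c>0$ such that, if $y\in V$ and $t=\operatorname{dist}(y,\operatorname{supp}\nu)>0$, then
$$\nu\big(U(y,2t)\cap\{|x^\perp|>ct\}\big)\ge ct^n .$$
Otherwise, rescaling and compactness give a uniform measure $\lambda$ with $\operatorname{dist}(0,\operatorname{supp}\lambda)=1$, whose restriction to $U_2$ is carried by $V$. Differentiation of measures gives $\lambda\le\mathcal L_V$ in $U_2$. A small ball centred at a support point nearest to $0$ has the same mass for both measures. This is impossible, since $\lambda(U_1)=0$.

By the claim and the Vitali lemma, the second quantity is at most $C\nu\{|x^\perp|>c\rho\}\lesssim\rho^{-q}\alpha^2$.

Finally, suppose that one of the two distances in the last assertion exceeds $2\rho$. A ball of radius $\rho$ in the corresponding integral bound gives $\rho^{n+q}\lesssim\alpha^2$. ∎

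From now on, integrals against $\nu$ are taken over $\{|x^\perp|\le1\}$. By Lemma 5.2, this does not affect (4.1) locally for $r\le2$. Put
$$\tau:=\nu-\mathcal L_V,\qquad u(\chi):=\int\chi(v)\,d\tau,\qquad \langle k\rangle:=\iint\chi(v)\,k(v-v'+w-w')\,d\tau(x)\,d\tau(x').$$

### 5.2. The singular part of the kernel

We say that $(H_\theta)$ holds if $|u(\chi)|\lesssim\alpha^\theta$ locally, uniformly over all $(\alpha,R)$-flat measures. Applying this hypothesis at every scale controls the singularities of $f$.

**Lemma 5.3.** *If $(H_\theta)$ holds and $0<\theta\le1$, then $|\langle k^\rho\rangle|\lesssim r^{-C}\rho^{2\gamma}\alpha^{2\theta}$.*

*Proof.* We first treat pairs with $\max(|x^\perp|,|x'^\perp|)>\rho$. Let $t\ge\rho$ and let $i$ be active. The set $\{x':|x'^\perp|\le t,\ |x_i'-c|\le t\}$ is locally covered by $O(t^{1-n})$ balls of radius $t$. Summing over parallel sets of this form gives
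$$\int_{|x'^\perp|\le t}\Xi_\rho(x-x')\,d(\nu+\mathcal L_V)(x')\lesssim t .$$
Integrate first in the point of smaller height. By (4.3) and Lemma 5.2, these pairs contribute at most a constant times
$$r^{-C}\rho^p\int_{|x^\perp|>\rho}|x^\perp|\,d\nu\lesssim r^{-C}\rho^{p+1-q}\alpha^2 .$$

For the other pairs, define for $y\in V$
$$\Delta(y):=\sup_G\ \rho^{-n}\Big|\int_{|x^\perp|\le\rho}G\Big(\frac{v-y}\rho,\frac w\rho\Big)d\tau\Big| .$$
The supremum is over functions $G$ vanishing for $|v|\ge1$ and satisfying $|\nabla_v^j\nabla_w^lG|\le1$ for $|w|\le1$, $j\le K$ and $l\le1$. Here $K$ and $R_1$ are the order and radius needed for $(H_\theta)$ on $V_2$. We always have $\Delta\lesssim1$.

If $\operatorname{dist}(y,\operatorname{supp}\nu)<\rho$, then $\nu_{y,\rho}$ is $(\alpha_y,R_1)$-flat, where
$$\alpha_y^2:=\rho^{-n}\int_{U(y,R_1\rho)}e(x/\rho)\,d\nu,\qquad\text{so that}\quad \int\alpha_y^2\,dy\lesssim\rho^{-q}\alpha^2 .$$
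Apply $(H_\theta)$ to $G(\cdot,0)$, and Cauchy–Schwarz to $|G(v,w)-G(v,0)|\le|w|$. This gives $\Delta(y)\lesssim\alpha_y^\theta$ when $\alpha_y$ is small, and otherwise that bound is trivial. Lemma 5.2 controls the measure of the remaining $y$. By Hölder's inequality,
$$\int\Delta^2\,dy\lesssim(\rho^{-q}\alpha^2)^\theta .$$

Let $\omega\in C_c^\infty(V_1)$ have integral $1$. Insert $1=\int\omega_\rho(v-y)\,dy$ in each of the two variables, and use the definition of $\Delta$ twice. By (4.3), the remaining pairs contribute at most a constant times
$$r^{-C}\rho^p\iint\Xi_\rho(y-y')\Delta(y)\Delta(y')\,dy\,dy'\lesssim r^{-C}\rho^{p+1}(\rho^{-q}\alpha^2)^\theta .$$
Here we used Young's inequality and the local bound $\int_V\Xi_\rho\lesssim\rho$. Since $p+1-q\theta\ge2\gamma$, the lemma follows. ∎

### 5.3. Comparing $\nu$ to $\mathcal L_V$

We integrate (4.1) against $\chi(v)\,d\nu(x)$ and expand. The inactive coordinates are removed by
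$$f(x)=f(v+w)-g(v)N(z)+O\big((|w|+N(z))N(z)\big).$$
In the term containing $f(v+w)$, write $\nu=\mathcal L_V+\tau$ in both variables. Use (4.2) in the two terms that are linear in $\tau$. Since $|x^\perp|\lesssim\alpha^\kappa$ on the support, the result is
$$\begin{aligned}
&\Lambda_r(\chi)+\frac1{2r^2}\int\Big(\chi\int_Vf_2+\chi*f_{2,r}\Big)(v)[w]\,d\nu+\langle f_r\rangle\\
&\qquad=r^{-p}\iint\chi(v)g_r(v-v')N(z-z')\,d\nu\,d\nu+O(r^{-C}\alpha^{2+\kappa\gamma}),
\end{aligned}\tag{5.1}$$
where
$$\Lambda_r(\chi):=u(\chi*f_{0,r})+\frac1r\int(\chi*f_{1,r})(v)\cdot w\,d\nu .$$

**Lemma 5.4.** *$(H_\theta)$ holds for every $\theta<2$. For $0<r\le2$,*
$$|\Lambda_r(\chi)|\lesssim r^{-C}\alpha^2,\qquad |\Lambda_r(\chi)-u(\chi)|\lessapprox r^2\alpha^2 .$$

*Proof.* Each $y\in V$ lies within $O(\alpha^\kappa)$ of the support. So (4.1) and Lemma 5.2 give
$$\Big|\int f_{0,r}(y-v)\,d\tau\Big|\lesssim r^{-n-1}\alpha^\kappa .$$
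Also $|u(\chi-\chi*f_{0,r})|\lesssim r$. Optimizing in $r$ proves $(H_\theta)$ for $\theta=\kappa/(n+2)$.

Assume now $(H_\theta)$ with $\theta\le1$. Lemma 5.3 and (5.1) give $|\Lambda_r(\chi)|\lesssim r^{-C}\alpha^{2\theta}$. Taylor expand $\chi$, using the parity of $f_0$ and $f_1$ and the vanishing first moments of $f_1$. For every $J$ we obtain
$$\Lambda_r(\chi)=u(\chi)+\sum_{j=2}^{J-1}c_j(\chi)r^j+O(r^J), \tag{5.2}$$
with $c_j(\chi)$ independent of $r$ and $J$.

Put $r_*=\alpha^{2/J}$. The polynomial in (5.2) is $O(r_*^{-C}\alpha^{2\theta})$ on $[r_*,2r_*]$. Its $j$-th coefficient is therefore $O_J(r_*^{-C-j}\alpha^{2\theta})$. As $J$ is arbitrary,
$$|u(\chi)|\lessapprox\alpha^{2\theta},\qquad |c_j(\chi)|\lessapprox\alpha^{2\theta}\quad\text{for each }j .$$
Thus $(H_{\theta'})$ holds for all $\theta'<2\theta$. Finitely many repetitions give $(H_1)$, and then all these bounds hold with $\theta=1$.

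For the last assertion, fix $\epsilon'>0$. When $r\le\alpha^{\epsilon'}$, use (5.2) with $(J-2)\epsilon'\ge2$. When $r\ge\alpha^{\epsilon'}$, use the separate bounds for $\Lambda_r$ and $u$. ∎

### 5.4. Comparing $\nu$ to a random graph

Fix an even, non-negative $\omega\in C_c^\infty(V_1)$ with integral $1$, with $\omega(0)>0$, and with $g>0$ on its support. We choose three scales
$$\rho_1\ll\rho_0\ll r_0 .$$
First, $\rho_1$ is a sufficiently small positive power of $\alpha$. Next, $\rho_0$ is dyadic and comparable to a sufficiently small power of $\rho_1$. Finally, $r_0=\alpha^{20\varepsilon}$, with $\varepsilon$ smaller still. These powers depend only on $\kappa$, $\gamma$ and the fixed exponents in the estimates of this subsection.

By $(H_1)$,
$$m(y):=\int\omega_{\rho_1}(y-v)\,d\nu=1+O(\rho_1).$$
Let $\mathbf w_y$ and $\mathbf z_y$ be the $W$- and $Z$-components of a random point with law $m(y)^{-1}\omega_{\rho_1}(y-v)\,d\nu$. Expectations involving distinct points $y$ are taken with respect to the product of these laws. Let $\bar w(y)$ and $\bar z(y)$ be the means, and let $S(y)\ge0$ be the covariance of $\mathbf w_y$. We have $\int\mathbb E\,e(\mathbf w_y+\mathbf z_y)\,dy\lesssim\alpha^2$. Define
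$$\begin{aligned}
\mathcal E_r(\chi)&:=-\frac1{2r^2}\iint\chi(y)\,\mathbb E\,f_{2,r}(y-y')[\mathbf w_y-\mathbf w_{y'}]\,dy\,dy',\\
\mathcal P_r(\chi)&:=r^{-p}\iint\chi(y)\,g_r(y-y')\,\mathbb E\,N(\mathbf z_y-\mathbf z_{y'})\,dy\,dy'.
\end{aligned}$$

**Lemma 5.5.** *For $r_0\le r\le2$,*
$$|\mathcal E_r(\chi)+\mathcal P_r(\chi)-u(\chi)|\lessapprox r^2\alpha^2, \tag{5.3}$$
$$\|f_{1,r}*\bar w\|_{L^2}\lesssim r^3\alpha. \tag{5.4}$$

*Proof.* By Lemma 5.3, replacing $\langle f_r\rangle$ by $\langle f_r*\psi_{\rho_0}\rangle$ costs $O(r^{-C}\rho_0^{2\gamma}\alpha^2)$. Expand the smoothed kernel to second order in $w-w'$. By (4.2), the remainder contributes $O((r\rho_0)^{-C}\alpha^{2+\kappa\gamma})$.

In every resulting term except the one bilinear in $w$ and $w'$, one integration is an application of $u$ to a smooth function. The other integration is against $u$, $w\,d\nu$ or $w\otimes w\,d\nu$. By $(H_{3/2})$, these terms are $O((r\rho_0)^{-C}\alpha^{5/2})$. Up to these errors,
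$$\langle f_r\rangle=-r^{-2}\iint\chi(v)\,(f_{2,r}*\psi_{\rho_0})(v-v')[w,w']\,d\nu\,d\nu .$$

In this integral and in the two explicit integrals of (5.1), replace $\nu$ by the law of $y+\mathbf w_y+\mathbf z_y$ integrated in $dy$. This moves $v$ by at most $\rho_1$ and changes weights by a factor $1+O(\rho_1)$. The cost is $O((r\rho_0)^{-C}\rho_1\alpha^2)$. Then remove $\psi_{\rho_0}$. By Lemma 4.1 and Young's inequality, this costs $O(r^{-C}\rho_0^\gamma\alpha^2)$.

With our choice of scales, every error is $O(r^2\alpha^2)$. The terms quadratic in $w$ add up to $-\mathcal E_r(\chi)$. Hence $\Lambda_r=\mathcal E_r+\mathcal P_r+O(r^2\alpha^2)$, and Lemma 5.4 gives (5.3).

Lemma 5.4 also gives
$$\Big|\int(\chi*f_{1,r})\cdot w\,d\nu\Big|\lesssim r^{-C}\alpha^{3/2}\|\chi\|_{C^K}.$$
With $\chi=\omega_{\rho_1}(\cdot-y)$, this reads $|f_{1,r}*(m\bar w)(y)|\lesssim\rho_1^{-C}\alpha^{3/2}\le\rho_1\alpha$. Since $m=1+O(\rho_1)$ and $\rho_1\le r_0^3$, (5.4) follows. ∎

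### 5.5. Comparing two scales

By (5.3), $\mathcal E_r+\mathcal P_r$ hardly depends on $r$. This forces $\bar w$ to have two derivatives down to scale $r_0$. For a fixed smooth cutoff $\chi$, put
$$G(r):=\int\min(|r\xi|^4,1)\,|\widehat{\chi\bar w}(\xi)|^2\,d\xi+\int\chi^2\operatorname{tr}S,$$
$$H(r):=r^{-2}\sup_{0<N(a)\le(2r)^p}\int\mathbb E|\mathbf w_{y+a}-\mathbf w_y|^2\,dy,$$
where $a\in V$ and the last integral is local.

**Lemma 5.6.** *For $r_0\le r\le1$, we have $G(r)\lessapprox r^4\alpha^2$ and $H(r)+\mathcal P_r(\chi^2)\lessapprox\alpha^2$.*

*Proof.* Suppose that, for some $b\ge0$, all cutoffs and all $r_0\le r\le1$,
$$H(r)+\mathcal P_r(\chi^2)\lessapprox r^{-b}\alpha^2. \tag{5.5}$$
This holds trivially for $b=q$. We show that it implies $G(r)\lessapprox r^{4-b}\alpha^2$, and also (5.5) with $\max(b-2,0)$ in place of $b$. Finitely many repetitions then prove the lemma.

*The inactive directions.* Put $P_a(y)=\mathbb E\,N(\mathbf z_{y+a}-\mathbf z_y)$. Since $g$ is even,
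$$\mathcal P_r(\chi^2)=r^{-p}\int g(a)\int\frac{\chi^2(y)+\chi^2(y+ra)}2\,P_{ra}(y)\,dy\,da .$$
Convexity gives $P_{2a}(y)\le2^{p-1}(P_a(y)+P_a(y+a))$. So $\mathcal P_{2r}(\chi^2)$ is at most the same integral with the weight $\frac14\sum_{j=-1}^2\chi^2(y+jra)$. Both weights equal $\chi^2(y+ra/2)+O(r^2)$. Using (5.5) with a larger cutoff, and (5.3) at $r$ and $2r$, we obtain the one-sided bound
$$r^2\big(\mathcal E_r(\chi^2)-\mathcal E_{2r}(\chi^2)\big)\lessapprox r^{4-b}\alpha^2. \tag{5.6}$$

*The quadratic term.* The left side of (5.6) equals
$$-\frac12\iint\chi^2(y)\,\mathbb E\,k_r(y-y')[\mathbf w_y-\mathbf w_{y'}]\,dy\,dy',\qquad k:=f_2-\tfrac14f_{2,2}.$$
The moments of $k$ of orders $1,2,3$ vanish, and $\int k=\frac34\int f_2$. By Lemma 4.2(1), the covariances contribute at least $c\int\chi^2\operatorname{tr}S-Cr^4\alpha^2$.

For the means, symmetrize the weight to $\frac12(\chi^2+\chi'^2)=\chi\chi'+O(r^2)$, where primes denote values at $y'$. Then use
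$$k_r[\chi\bar w-\chi'\bar w']=\chi\chi'\,k_r[\bar w-\bar w']+\chi(\chi-\chi')\,k_r[\bar w]+\chi'(\chi'-\chi)\,k_r[\bar w'].$$
The last two terms integrate to $O(r^4\alpha^2)$, by the vanishing moments. Plancherel's theorem shows that the means contribute
$$\int\Sigma(r\xi)[\widehat{\chi\bar w}(\xi)]\,d\xi+O\big(r^4\alpha^2+r^4H(r)\big). \tag{5.7}$$

*The linear term.* Let $r\le t\le1$. Write
$$\chi'\bar w'=\chi\bar w'+(\chi'-\chi)(\bar w'-\bar w)+(\chi'-\chi)\bar w .$$
By (5.4) and $f_{1,t}*\chi=O(t^3)$, we get $\|f_{1,t}*(\chi\bar w)\|_2^2\lesssim t^6\alpha^2+t^4H(t)$. Therefore
$$\int_r^1\Big(\frac rt\Big)^4\|f_{1,t}*(\chi\bar w)\|_2^2\,\frac{dt}t\lessapprox r^{4-b}\alpha^2. \tag{5.8}$$

*Conclusion.* Add a large multiple of (5.8) to (5.6), and use (5.7). For $2T\le|\xi|\le T/r$, the range $T\le t|\xi|\le2T$ in (5.8) supplies the extra term of Lemma 4.2(3). For $|\xi|\ge T/r$ no extra term is needed. Frequencies $|\xi|\le2T$ contribute $O(r^4\alpha^2)$. Hence $G(r)\lessapprox r^{4-b}\alpha^2$.

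Now take $\chi=1$ on a sufficiently large disc and split the frequencies dyadically. This gives
$$H(r)\lesssim\alpha^2+\sum_{j\ge0,\ 2^jr\le1}(2^jr)^{-2}G(2^jr)\lessapprox r^{-\max(b-2,0)}\alpha^2 .$$
Finally, $|\mathcal E_r|\lesssim H(r)$ and $|u(\chi^2)|\lessapprox\alpha^2$. So (5.3) gives the same bound for $\mathcal P_r(\chi^2)$. ∎

*Proof of Proposition 5.1.* Take $r=r_0$, and set $A^w=\omega_r*\bar w$ and $A^z=\omega_r*\bar z$. Since $\omega$ is even, both $|1-\int\omega(v)\cos(\xi\cdot v)\,dv|$ and $|\xi|^2|\hat\omega(\xi)|$ are $O(\min(|\xi|^2,1))$. The bound on $G(r)$ therefore gives
$$\|A^w\|_{H^2}\lessapprox\alpha,\qquad \int\mathbb E|\mathbf w_y-A^w(y)|^2\,dy\lessapprox r^4\alpha^2 .$$
Consequently $r^{-1}(\mathbf w_y-\mathbf w_{y-ra})$ differs from $\nabla A^w(y)a$ by $\lessapprox r\alpha$ in $L^2$, uniformly for bounded $a\neq0$. As $f_2\in L^1$,
$$\Big|\mathcal E_r(\chi)-\int\chi\,\mathcal Q(\nabla A^w)\Big|\lessapprox r\alpha^2 .$$

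Since $g\gtrsim1$ on $\operatorname{supp}\omega$, Jensen's inequality gives
$$r^p|\nabla A^z(y)|^p+\mathbb E\,N(\mathbf z_y-A^z(y))\lesssim\int g_r(y-y')\,\mathbb E\,N(\mathbf z_y-\mathbf z_{y'})\,dy' .$$
Thus $\mathcal P_r(\chi)\ge c\int\chi|\nabla A^z|^p$ for $\chi\ge0$, and $\int\mathbb E\,N(\mathbf z_y-A^z(y))\,dy\lessapprox r^p\alpha^2$.

Recall that $r=\alpha^{20\varepsilon}$. Assertion (1) follows, and (5.3) gives (3). For (2), let $\rho$ be a small constant multiple of $\rho_1$, so that $\omega_{\rho_1}\gtrsim\rho^{-n}$ on $V_\rho$. Our choice of $\rho_1$ allows $\rho\ge\alpha^{\kappa/2}$, and the mass bounds follow from Lemma 5.2. ∎

## 6. Size of $F_2$ and the end of the proof of the Main Lemma

We return to Section 3. For each cube $I$, apply Proposition 5.1, with $C\alpha$ in place of $\alpha$, to the flat measure of Lemma 3.3. Put
$$\ell=\ell(I),\qquad A_I(y):=c_I+\ell A\big((y-y_I)/\ell\big),\qquad y\in3I .$$
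For fixed $\alpha$, the integrals in Proposition 5.1(2) test the measure against an equicontinuous family of compactly supported functions. The same is true in (3), after inserting a cutoff in $x^\perp$. So for small $\eta$ these estimates, and the mass bounds, pass to $\mu$ with larger constants.

Fix $\chi_0\in C_c^\infty(V_3)$ with $\chi_0=1$ on $V_2$. After rescaling, we have
$$\int_{3I}\big(|\nabla A_I^w|^2+\ell^2|\nabla^2A_I^w|^2\big)\lesssim\alpha^{2-2\varepsilon}\ell^n, \tag{6.1}$$
$$(\rho\ell)^{-n}\int_{3I}\int_{U(y+c_I,\rho\ell)}e\Big(\frac{x-A_I(y)}\ell\Big)d\mu(x)\,dy\lesssim\alpha^{2+16\varepsilon}\ell^n, \tag{6.2}$$
$$\int_{|x^\perp|\le1}(\varphi_I\chi_0^2)(v)\,d\mu\ge\int_V\varphi_I\chi_0^2\big(1+\mathcal Q(\nabla A_I^w)+c|\nabla A_I^z|^p\big)-C\alpha^{2+16\varepsilon}\ell^n. \tag{6.3}$$
From now on, $A=A^w+A^z$ denotes the glued map $\sum_I\varphi_IA_I$. It is uniformly $o(1)$ on $V_4$.

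**Lemma 6.1.** *If $\eta$ is small in terms of $\alpha$, then*
$$\int_{V_2}\big(|\nabla A^w|^2+|\nabla A^z|^p\big)\lesssim\alpha^{2+2\varepsilon}.$$

*Proof.* Suppose that $2I$ meets $V_3$ and $2J$. We have $|c_I-c_J|\lesssim\alpha^\kappa\ell\ll\rho\ell$. For $y\in3I\cap3J$, the ball $U(y+c_I,\rho\ell/10)$ is therefore contained in the balls of (6.2) for both cubes. Averaging over it gives
$$\int_{3I\cap3J}e\Big(\frac{A_I-A_J}{\ell}\Big)\lesssim\alpha^{2+16\varepsilon}\ell^n .$$
The set $3I\cap3J$ is a box with sides comparable to $\ell$. Interpolating between $L^2$ and $H^2$ on it, with (6.1), gives
$$\int_{3I\cap3J}|\nabla(A_I^w-A_J^w)|^2\lesssim\alpha^{2+7\varepsilon}\ell^n.$$
Since $A-A_I=\sum_J\varphi_J(A_J-A_I)$, it follows that
$$\int_{2I}\big(|\nabla(A^w-A_I^w)|^2+|\nabla(A^z-A_I^z)|^p\big)\lesssim\alpha^{2+7\varepsilon}\ell^n .$$
By (6.1) and Cauchy–Schwarz, we may replace $A_I$ by $A$ in (6.3). The price is a smaller $c$ and an error $O(\alpha^{2+2\varepsilon}\ell^n)$.

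Now sum over $I$. The left sides add up to $\int_V\chi_0^2+o(1)$, because $\mu$ is close to $\mathcal L_V$. Hence
$$\int\chi_0^2\big(\mathcal Q(\nabla A^w)+c|\nabla A^z|^p\big)\le C\alpha^{2+2\varepsilon}+o(1).$$
Lemma 4.2(2), applied to $\chi_0A^w$, gives
$$\int\chi_0^2\,\mathcal Q(\nabla A^w)\ge c\int\chi_0^2|\nabla A^w|^2-C\int_{V_3}|A^w|^2 .$$
The last integral is $o(1)$, which finishes the proof. ∎

**Lemma 6.2.** *If $\alpha$ is small, and $\eta$ is small in terms of $\alpha$, then $\mu(F_2)\lesssim\alpha^{2\varepsilon}$.*

*Proof.* Let $x\in F_2$ satisfy $h(x)>h_0$. Choose $t=t_x$ with $\max(h_0,h(x)/2)<t\le h(x)$ and $\beta(x,t)>\alpha$. Put $T_x:=V\cap U(\pi x,2t)\subset V_2$.

On $T_x$ we have $D\le5t$. So every cube $I$ that meets $\pi U(x,t)$ has $\ell(I)\le t$ and $2I\subset T_x$. Let $c$ be the mean of $A$ on $T_x$. By (3.4) and the bounds $|A_J-c_J|\le\ell(J)$, we have $|c-x^\perp|\lesssim t$.

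By (3.4) again, each $x'\in F'\cap\pi^{-1}(I)$ belongs to $U(y+c_I,\rho\ell(I))$ for all $y\in V$ with $|y-\pi x'|<\rho\ell(I)/2$. Average over these $y$. Using (6.2), the upper mass bound, and the estimate for $A_I-A_J$ in the previous proof, we get
$$\int_{F'\cap\pi^{-1}(I)}e\Big(\frac{x'-c}t\Big)d\mu(x')\lesssim\alpha^{2+16\varepsilon}\ell(I)^n+\int_{2I}e\Big(\frac{A-c}t\Big).$$
Sum over $I$, and apply the Poincaré inequality with exponents $2$ and $p$. Since $\beta(x,t)>\alpha$,
$$\alpha^2t^n\lesssim\mu(U(x,t)\setminus F')+\alpha^{2+16\varepsilon}t^n+\int_{T_x}\big(|\nabla A^w|^2+|\nabla A^z|^p\big).$$
For small $\alpha$, the middle term is absorbed.

By the Vitali lemma, choose disjoint discs $T_{x_j}$ such that the discs $5T_{x_j}$ cover the projections of all these points $x$. Lemma 3.2 shows that $F'\cap\pi^{-1}(5T_{x_j})\subset U(x_j,Ct_{x_j})$. By (3.2) and Lemma 6.1,
$$\mu\{x\in F_2:h(x)>h_0\}\lesssim\sum_jt_{x_j}^n\lesssim\alpha^{-2}\big(o(1)+\alpha^{2+2\varepsilon}\big).$$
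This bound is independent of $h_0$, so we may let $h_0\to0$. ∎

*Proof of Lemma 2.2.* Let $\Gamma\supset F_0$ be the graph of Lemma 3.2. By (3.2) and Lemma 6.2,
$$\mu(F\cap\Gamma\cap U_1)\ge\mu(U_1)-\mu(U_1\setminus F')-\mu(F_2)\ge\mathcal L_V(U_1)-o(1)-C\alpha^{2\varepsilon}.$$
Choose first $\alpha$ and then $\eta$ so that the right side is at least $\frac12\mathcal L_V(U_1)$. ∎

## 7. Blow-up

It remains to find a flat blow-up. The argument combines two familiar ideas. One is that a non-zero barycentre confines blow-ups to a hyperplane; it goes back to Marstrand, and is used for general norms in [DM25]. The other is that a divergence constraint makes blow-ups translation invariant, as in [AS97, FM99].

*Proof of Proposition 2.4.* Consider all limits of $\nu_{y_k,t_k}$, where $y_k\in\operatorname{supp}\nu$, $y_k\to0$ and $t_k\to0$. They form a non-empty compact family of uniform measures. This family is invariant under $\lambda\mapsto\lambda_{y,t}$ for $y\in\operatorname{supp}\lambda$ and $t>0$. By Zorn's lemma, it contains a minimal non-empty compact invariant subfamily $\mathcal T$.

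The members of $\mathcal T$ supported in a given subspace form a compact invariant subfamily. So do those invariant under translations by a given subspace. By minimality, all members have supports spanning the same subspace $Y$, and they have the same largest subspace $V\subset Y$ of translation invariance. Let $k=\dim V$. Below, gradients are taken within $Y$, and the normalization of $f$ is irrelevant.

Fix $\lambda\in\mathcal T$. The $C^1$ function $x\mapsto\int f((y-x)/t)\,d\lambda(y)$ is constant on $\operatorname{supp}\lambda$. Its gradient at a support point is thus orthogonal to the support of every blow-up at that point. These supports span $Y$, so
$$\int\nabla f\Big(\frac{y-x}t\Big)d\lambda(y)=0\qquad(x\in\operatorname{supp}\lambda,\ t>0).$$
For $\chi\in C_c^\infty(Y)$, Fubini's theorem and the oddness of $\nabla f$ now give
$$0=t^{-s-1}\iint(\chi(y)-\chi(x))\,\nabla f\Big(\frac{y-x}t\Big)d\lambda\,d\lambda=\int M_t\nabla\chi\,d\lambda+O(t),$$
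where $M_t(x):=\int\nabla f(y)\,y^{\mathsf T}\,d\lambda_{x,t}(y)$. These matrices are uniformly bounded. A weak-$*$ limit $M\in L^\infty(\lambda)$ as $t\to0$ satisfies $\int M\nabla\chi\,d\lambda=0$.

Blow up at a $\lambda$-Lebesgue point $x$ of $M$. The limit $\lambda'\in\mathcal T$ satisfies $M(x)\int\nabla\chi\,d\lambda'=0$ for all $\chi$. It is therefore invariant along each row of $M(x)$, so these rows lie in $V$. If $P$ is the orthogonal projection onto $Y\cap V^\perp$, we conclude that $MP=0$ almost everywhere.

We can also compute the trace of $MP$. The number $m:=\int f\,d\lambda'>0$ is the same for all $\lambda'\in\mathcal T$. Differentiating $\int f(y/t)\,d\lambda'=mt^s$ gives
$$\int\nabla f(y)\cdot y\,d\lambda'=-sm.$$
Integrating by parts along $V$ gives
$$\int\nabla f(y)\cdot(y-Py)\,d\lambda'=-km.$$
Hence $\operatorname{tr}(M_tP)=(k-s)m$ on $\operatorname{supp}\lambda$. It follows that $s=k$.

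Finally, write $\lambda=\mathcal L_V\otimes\lambda''$, with $\lambda''$ a Radon measure on $V^\perp$. By dominated convergence, as $t\to0$,
$$1=t^{-k}\lambda(B(0,t))=\int\mathcal L_V\big(B(-y/t,1)\big)\,d\lambda''(y)\longrightarrow\lambda''(\{0\}).$$
So $\lambda\ge\mathcal L_V$. Both measures give mass $t^k$ to every ball $B(0,t)$, and therefore $\lambda=\mathcal L_V$. ∎

## Appendix A. Properties of the kernel

*Proof of Lemma 4.1.* For $x\in X$, let $m(x)$ be the minimum of $1$ and of the numbers $|x_i|$ with $i$ active. The chain rule gives
$$|\nabla^jf(x)|\lesssim_j m(x)^{-\max(j-p,0)}. \tag{A.1}$$
Put $k=\lceil p\rceil\ge2$. The function $f$ is $C^{k-1}$, and its weak derivatives of order $k$ obey (A.1). Each active coordinate is a non-zero functional on $V$. So in any translate of $V$, the part of $\operatorname{supp}f$ where $m\le t$ has measure $O(t)$.

Let $a\in X$ be small. We estimate $\nabla^2f(\cdot+a)-\nabla^2f$ in $L^1$ on a translate of $V$. Where $m\le C|a|$, bound the two terms separately by (A.1). Elsewhere, use the mean value theorem and (A.1) with $j=3$. Both parts contribute $O(|a|^\gamma)$. This proves the first assertion, and Taylor's formula gives (4.2). For large increments, both claims follow from the uniform $L^1$ bound for $\nabla^2f$ on translates of $V$.

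For (4.3), note that (A.1) holds for $f_r$ and $j\le k+2$, with an extra factor $r^{-C}$. The case $\rho=1$ is immediate. For $\rho<1$, the kernel $\nabla_v^j(\psi_\rho-\psi_{2\rho})$ is bounded by $C_j\rho^{-n-j}$, is supported in a disc of radius $O(\rho)$, and annihilates polynomials of degree at most $k+2$. We convolve it with $\nabla_w^lf_r$.

The mean of $|\nabla^kf_r|$ over any such disc parallel to $V$ is $O(r^{-C}\rho^{p-k})$, because $-1<p-k\le0$. The Poincaré inequality of order $k-l$ therefore gives
$$|\nabla_v^j\nabla_w^lk^\rho|\lesssim r^{-C}\rho^{p-j-l}$$
everywhere. This suffices where $m\le C\rho$. Where $m>C\rho$, Taylor's formula with derivatives of total order $k+2$ gives the bound
$$r^{-C}\rho^{k+2-j-l}m^{p-k-2}\le r^{-C}\rho^{p-j-l}(\rho/m)^2 .$$
In this region $(\rho/m)^2\lesssim\Xi_\rho$, and (4.3) follows. ∎
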